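# Finite covers of hyperbolic 3-manifolds with near-optimal spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed hyperbolic 3-manifold has finite covers of arbitrarily large degree whose new Laplace eigenvalues are all at least $1-\varepsilon$. This proves a conjecture of Magee and Thomas. We also show that every number in $[0,1]$ is a limit of spectral gaps of closed arithmetic hyperbolic 3-manifolds.

## 1. Introduction

The spectrum of the Laplacian on $\mathbb H^3$ is $[1,\infty)$, so closed hyperbolic 3-manifolds with volume tending to infinity have $\limsup\lambda_1\le1$. For a finite cover $M'\to M$, let $\lambda_{\rm new}(M')$ be the least eigenvalue on the orthogonal complement of the functions lifted from $M$. If it is positive, $M'$ is connected.

Magee and Thomas [MT, Conjecture 1.5] conjectured that every closed hyperbolic 3-manifold has covers with $\lambda_{\rm new}\ge1-o(1)$. Sarnak conjectured that the closure of the set of spectral gaps of finite-volume hyperbolic 3-orbifolds consists of $[0,1]$ and a discrete set above $1$ (see [HPRT]).

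**Previous results.** The analogues for surfaces were proved in [HM, LM, HP]. In dimension three, the best results I know are these.

- Magee and Thomas [MT] obtained the bound $1-o(1)$ for flat unitary bundles. By Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP], the holonomy can be taken finite. Neither result gives covers.
- For $\lambda_1$ of manifolds of unbounded volume, the record is $975/1024$. It holds for congruence manifolds, by the Blomer–Brumley extension [BB] of the Kim–Sarnak bound.
- Hide, Petri, Roig-Sanchis and Thomas [HPRT] showed that spectral gaps of arithmetic 3-orbifolds are dense in $[0,\lambda_*]$, for a constant with $0.0014<\lambda_*<0.88$.

**New results.** Write $\lambda_0$ for the bottom of the $L^2$-spectrum.

**Theorem 1.** *Let $M=\Gamma\backslash\mathbb H^3$ be a closed hyperbolic 3-manifold, and let $B<\Gamma$ be a convex cocompact subgroup of infinite index, possibly trivial. There are connected finite covers $M_i\to M$, of degrees tending to infinity, with*
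$$\lambda_{\rm new}(M_i)\longrightarrow\lambda_0(B\backslash\mathbb H^3).$$

**Corollary 2.** *For every closed hyperbolic 3-manifold $M$ and every $\lambda\in[0,1]$, there are such covers with $\lambda_{\rm new}(M_i)\to\lambda$. In particular, the Magee–Thomas conjecture holds.*

**Corollary 3.** *For every $\lambda\in[0,1]$ there are closed orientable arithmetic hyperbolic 3-manifolds $M_i$ with $\operatorname{vol}M_i\to\infty$ and $\lambda_1(M_i)\to\lambda$.*

Corollary 3 proves the part of Sarnak's conjecture concerning $[0,1]$. We do not address the part above $1$.

**The idea.** Canary, Minsky and Taylor [CMT, §4] showed that a Kleinian group assembled from Fuchsian pieces has critical exponent close to $1$, hence $\lambda_0$ close to $1$, once the pieces are pulled far apart. Such groups are nonamenable, yet they cost almost nothing spectrally.

We therefore do not seek strong convergence to the regular representation. We allow our covers to fail to expand along chains of nearly geodesic surfaces, and we pull these chains apart (Lemma 5). This freedom lets us attach commuting random permutations to crossing surfaces.

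The covers are analysed by a trace method in the tradition of [Bor, MOP]. The "registers" below are related to the tensor channels of [MT].

## 2. Cubulation and pulling apart

Let $\delta_0$ be the maximum of $1$ and the critical exponent of $B$. By Sullivan [S], $\delta_0<2$ and $\lambda_0(B\backslash\mathbb H^3)=\delta_0(2-\delta_0)$. Fix $\varepsilon>0$ with
$$\delta:=\delta_0+3\varepsilon<2.$$
We use three known results.

**(A)** $\Gamma$ acts freely and cocompactly on a CAT(0) cube complex $\mathcal X$ whose hyperplane stabilizers are quasiconvex with critical exponent less than $1+\varepsilon$.

Indeed, for every $K>1$, any two points at infinity are separated by the limit set of a $K$-quasi-Fuchsian surface subgroup ([KM]; see [KW, §1]). Such a limit set has dimension at most $K$. By [BW, Theorem 1.4], finitely many of these subgroups cubulate $\Gamma$, with hyperplane stabilizers commensurable to their conjugates.

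**(B)** $B$ acts cocompactly on a nonempty convex subcomplex $\mathcal B\subset\mathcal X$ [H].

**(C)** Any product of finitely many quasiconvex subgroups of $\Gamma$ is closed in the profinite topology. This is Minasyan's theorem [Mi], which applies because quasiconvex subgroups of $\Gamma$ are separable [A, HW].

Fix a vertex $o\in\mathcal B$ and an equivariant map $\mathcal X^0\to\mathbb H^3$. This map is a quasi-isometry. We write $d$ for the hyperbolic distance between images of vertices. Paths and geodesics in $\mathcal X$ are edge paths, and their *length* is the number of edges. "Near" means within a bounded distance.

A *piece* is a hyperplane carrier or a translate of $\mathcal B$. Pieces are convex and form a locally finite family with finitely many orbits. Each has $O(e^{(\delta_0+\varepsilon)r})$ vertices in any $d$-ball of radius $r$. A hyperplane *cuts* a piece if it is dual to one of its edges.

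**Lemma 4.** *For each $m\ge2$ there is a finite-index normal subgroup $\Gamma^\circ\lhd\Gamma$ with the following property. Let $H,H'$ be hyperplanes crossed by a common path of length at most $m$, and let $g\in\Gamma^\circ$. If $H$ and $gH'$ are equal, cross, or cut a common piece, then the same relation holds between $H$ and $H'$.*

*Proof.* Fix $H,H'$ and one of the relations. By cocompactness and local finiteness, the set of $g\in\Gamma$ with $H$ related to $gH'$ is a finite union of translates of products of at most three quasiconvex subgroups. For the third relation, these products are $\operatorname{Stab}(H)\operatorname{Stab}(\mathcal P)\,a\operatorname{Stab}(H')$ with $\mathcal P$ a piece.

If this set omits $1$, then by (C) it is disjoint from a finite-index normal subgroup. Intersect these subgroups over the finitely many orbits of pairs $H,H'$. ∎

Let $S$ be the finite set of $\Gamma^\circ$-orbits of hyperplanes, called *types*. An edge has the type of its hyperplane. Two types *commute* if they contain crossing hyperplanes. Let $W$ be the resulting right-angled Coxeter group on $S$. The *star* $\operatorname{st}(s)$ consists of $s$ and the types commuting with $s$.

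By Lemma 4, the edges at a vertex have distinct types, and two of them span a square exactly when their types commute. So consecutive edges of commuting types can be *swapped* across a square. In the word spelled by a geodesic, any two occurrences of $s$ are therefore separated by a letter outside $\operatorname{st}(s)$. That is, the word is reduced in $W$.

Let $\mathcal R=S\sqcup\{*\}$ be the set of *registers*. Put $T_s=\operatorname{st}(s)$, and let $T_*$ be the set of types of edges of $\mathcal B$. Each $T_\rho$ is the set of edge types of some piece. A path is *quiet* if all its types lie in a single $T_\rho$.

**Lemma 5 (pulling apart).** *If $m$ is large, then for every vertex $v$, only $O(e^{\delta r})$ vertices $v'$ with $d(v,v')\le r$ are joined to $v$ by a quiet geodesic.*

*Proof.* The constants $C$ in this proof are independent of $m$ and $\Gamma^\circ$. Cut a quiet geodesic from $v$ to $v'$ into at most $C(r/m+1)$ subpaths of length at most $m$.

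The first and last hyperplanes of a subpath have $\Gamma^\circ$-translates cutting a common piece. By Lemma 4, they cut a common piece themselves. Using this piece and their two carriers, we can join the endpoints of the subpath by three geodesics, each contained in a piece. By thinness of quadrilaterals, the subpath splits into three intervals, each near a piece.

Thus the whole geodesic splits into $p=\lceil C(r/m+1)\rceil$ intervals, possibly trivial, each near a piece. By the Morse lemma, their endpoint distances $r_i$, rounded up, satisfy $\sum r_i\le r+Cp$. The number of possible $v'$ is at most
$$\sum_{(r_i)}\prod_{i=1}^pCe^{(\delta_0+\varepsilon)r_i}\le e^{(\delta_0+2\varepsilon)(r+Cp)}\Big(C\sum_{j\ge0}e^{-\varepsilon j}\Big)^p.$$
For large $m$ this is $O(e^{\delta r})$. ∎

Fix such $m$ and $\Gamma^\circ$. From now on $n$ is a large integer. Implied constants may depend on all choices made so far, but not on $n$.

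## 3. The covers

Given a quotient $G$ of $W$, let $G_s$ be the image of $\langle\operatorname{st}(s)\rangle$. For a vertex $v$, let $\theta(v)\in G$ be the element spelled by any path from $o$ to $v$. It is well defined because $\mathcal X$ is simply connected.

**Lemma 6.** *There is a quotient $G$ of order $e^{O(n)}$ such that:*

1. *The fibres of $\theta$ are the orbits of a subgroup $\Gamma_n\lhd\Gamma^\circ$ of index at most $|G|$.*
2. *If $A\subset S$ lies in no star, then $\bigcap_{s\in A}G_s=1$.*
3. *If $v,v'$ are joined by a path of length at most $2n$ and $\theta(v)G_s=\theta(v')G_s$, then $s$-edges at $v$ and $v'$ are dual to the same hyperplane.*

*Proof.* Let $s\in S$ move each vertex along its $s$-edge, fixing the vertex if there is no such edge. This defines a right action of $W$ commuting with $\Gamma^\circ$; it is the canonical completion of [HW].

Let $W'$ consist of the elements that act trivially on $\Gamma^\circ\backslash\mathcal X^0$ and are trivial modulo $3^{4n+1}$ in the integral Tits representation. That representation is faithful, and words of length $j$ have entries of size at most $3^j$. So $W'$ contains no nontrivial element of length at most $4n$.

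Let $r_A:W\to\langle A\rangle$ be the retraction killing $S\setminus A$, and put
$$G=W\Big/\bigcap_{A\subset S}r_A^{-1}(W').$$
Then $|G|=e^{O(n)}$. Since $r_Ar_{A'}=r_{A\cap A'}$, the retractions descend to $G$.

For (1), $\theta(v)$ determines $\Gamma^\circ v$, and $\theta(\gamma v)=\theta(\gamma o)\theta(v)$ for $\gamma\in\Gamma^\circ$. Take $\Gamma_n$ to be the kernel of $\gamma\mapsto\theta(\gamma o)$.

For (2), we have $\bigcap_{s\in A}\operatorname{st}(s)=\emptyset$. An element of all the $G_s$ is fixed by all the $r_{\operatorname{st}(s)}$, hence by $r_\emptyset$.

For (3), let $b$ be spelled by a geodesic from $v$ to $v'$. The element $b^{-1}r_{\operatorname{st}(s)}(b)$ lies in $W'$ and has length at most $4n$, so it is trivial. Hence all letters of $b$ lie in $\operatorname{st}(s)$, and the $s$-edges along the geodesic are parallel. ∎

Put
$$q=2^{n^9},\qquad Y=\mathbb F_q^{\mathcal R},\qquad U_s=\{y\in Y:\ y_\rho=0\text{ whenever }s\in T_\rho\}.$$
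A *state* is a pair $(v,y)\in\mathcal X^0\times Y$. A *label* of type $s$ is a triple $(s,gG_s,b)$ with $g\in G$ and $b\in\mathbb F_q$. The label of an $s$-edge at the state $(v,y)$ is
$$\mu=(s,\ \theta(v)G_s,\ y_s).$$
The definitions give the following property.

> $(\ast)$ Crossing an edge of type $t\in\operatorname{st}(s)$, while adding an element of $U_t$ to $y$, does not change the label of the $s$-edge.

Let $f$ assign to each label $\mu$ of type $s$ an element $f(\mu)\in U_s$. Transport $y$ along an edge by $y\mapsto y+f(\mu)$. By $(\ast)$, transport around a backtrack or a square is trivial. So transport along a path $\sigma$ depends only on its endpoints, and it is $\Gamma_n$-invariant. Let $A(\sigma)$ be its permutation matrix on $\ell^2(Y)$.

The group $\Gamma$ acts on $Z=(\Gamma_n\backslash\Gamma)\times Y$ by $(\Gamma_ng,y)\gamma=(\Gamma_ng\gamma,y')$, where $y'$ is the transport of $y$ from $go$ to $g\gamma o$. Hence it acts on the set $X$ of sections of $Z\to\Gamma_n\backslash\Gamma$.

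**Our cover $M_X\to M$ is the one with monodromy $X$.** Its new spectrum is the spectrum of the Laplacian twisted by $\ell^2_0(X)$, the functions of mean zero. Let $\chi$ be the character of this representation.

Let $g_1,\dots,g_k$ represent $\Gamma_n\backslash\Gamma$, so that $|X|=|Y|^k$. Let $\Gamma_n'$ be the normal core of $\Gamma_n$ in $\Gamma$. Since $\Gamma_n$ has boundedly many conjugates, $k$, $[\Gamma:\Gamma'_n]$ and $\log|X|$ are all $e^{O(n)}$. If $w\in\Gamma_n'$ and $\sigma$ joins $o$ to $wo$, then
$$\chi(w)=\prod_{j=1}^k\operatorname{tr}A(g_j\sigma)-1.\tag{1}$$

**Lemma 7.** *For any choices of $f$, we have $\limsup_{n\to\infty}\lambda_{\rm new}(M_X)\le\lambda_0(B\backslash\mathbb H^3)$.*

*Proof.* Let $V\subset\ell^2(Z)$ consist of the functions with mean zero on every fibre. Summing a function over a section embeds $V$ equivariantly in $\ell^2_0(X)$.

Let $\xi$ be the normalized indicator of $\{(\Gamma_ng,y):g\in\Gamma^\circ,\ y_*=0\}$. It is fixed by $B^\circ=B\cap\Gamma^\circ$, because transport inside a $\Gamma^\circ$-translate of $\mathcal B$ preserves $y_*$. Its projection to $V^\perp$ has squared norm $1/q$.

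Let $\varphi$ be the normalized indicator of a small ball that embeds in $M$, and extend $\varphi\otimes\xi$ equivariantly to $\psi$. The heat kernel is positive, and $\langle\gamma\xi,\xi\rangle\ge1_{B^\circ}(\gamma)$. Therefore
$$q^{-1}+e^{-t\lambda_{\rm new}(M_X)}\ \ge\ \langle e^{-t\Delta}\psi,\psi\rangle\ \ge\ \langle e^{-t\Delta}\varphi,\varphi\rangle_{B^\circ\backslash\mathbb H^3}.$$
The right side is independent of $n$. Its exponential decay rate is $\lambda_0(B^\circ\backslash\mathbb H^3)=\lambda_0(B\backslash\mathbb H^3)$ [CK]. Let $n\to\infty$, then $t\to\infty$. ∎

## 4. Repeated labels

We choose $f$ in two rounds. Put $D=2^{n^5}$. A *key* is a pair $c=(\mu,u)$ of a label and an index $u\in\{1,\dots,D\}$. First we fix a value $F(c)\in U_s$ for each key of type $s$. Then we set
$$f(\mu)=F(\mu,\iota(\mu)),$$
where the indices $\iota(\mu)$ are independent and uniform.

A *track* is a sequence of states over a geodesic, together with an index $u$ at each step, such that the step adds $F(\mu,u)$, where $\mu$ is its label. The indices are arbitrary, so tracks depend only on $F$. By $(\ast)$, reversing a track or making a swap gives a track with the same keys and end states. A track is *short* if its length is at most $L=C_1n^3$, where the constant $C_1$ is specified in §5.

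Fix states $z,z'$. For a track $\tau$ starting at one of them and for $s\in S$, let $x_s(\tau)$ be the formal sum, modulo $2$, of its initial state and those of its keys whose types lie outside $\operatorname{st}(s)$. The final value of $y_s$ is a linear function of $x_s(\tau)$. Let $N_s$ be the span of all $x_s(\tau)+x_s(\tau')$, where $\tau,\tau'$ are short tracks from $z$ or $z'$ with the same final value of $y_s$.

**Lemma 8.** *For large $n$, one can choose $F$ so that:*

1. *For each label $\mu$ of type $s$ and each nontrivial character $\eta$ of $U_s$, we have $\big|D^{-1}\sum_u\eta(F(\mu,u))\big|\le D^{-1/3}$.*
2. *For all $z,z',s$, we have $\dim N_s\le2|\mathcal R|+2$.*

*Proof.* Choose the $F(c)$ independently and uniformly. By Hoeffding's inequality, (1) fails with probability at most $e^{O(n^9)}e^{-D^{1/3}/2}=o(1)$.

Suppose (2) fails for $z,z',s$. Then $2|\mathcal R|+3$ pairs of tracks give independent elements of $N_s$. Eliminating the symbols $z,z'$ leaves $2|\mathcal R|+1$ independent $\mathbb F_2$-linear relations among the values $F(c)_s$, where $c$ runs over the keys on these tracks with type outside $\operatorname{st}(s)$.

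There are $e^{O(n^8)}$ choices for the words and index sequences of the tracks. Fix one choice, and follow the tracks, revealing $F(c)$ when $c$ is first used. The relevant values $F(c)_s$, listed in order of appearance, are independent and uniform. There are $O(L)$ of them, and we pad the list to a fixed length with further independent values. There are $2^{O(L)}$ possible systems of relations, each holding with probability $q^{-2|\mathcal R|-1}$.

Modulo $\Gamma_n$ there are at most $|G|q^{|\mathcal R|}$ states. So (2) fails with probability at most $e^{O(n^8)}/q=o(1)$. ∎

Fix such an $F$. The rest of this section is deterministic.

**Lemma 9.** *Fix $z,z'$ and consider short tracks starting at either. There are a set $\mathcal A$ of $e^{O(n^2\log n)}$ vertices and, for each label $\mu$ on these tracks, a sequence of keys $\kappa_\mu$, such that:*

1. *If a step has label $\mu$, the part of the track before it can be rearranged by swaps into three consecutive tracks. The first ends over a vertex of $\mathcal A$, the second has key sequence $\kappa_\mu$, and the third is quiet.*
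2. *If $\mu$ occurs twice on one track, then $\kappa_\mu$ is empty.*

*Proof.* By Lemma 8(2), boundedly many tracks supply bases for all the $N_s$. Call the $O(L)$ keys on these tracks *core* keys, and call all other keys *fresh*. We use the same words for steps.

For a step with label $\mu$ of type $s$, let $\Phi(\mu)$ be the set of fresh keys of type outside $\operatorname{st}(s)$ that occur an odd number of times before the step. This set depends only on $\mu$, because no element of $N_s$ involves a fresh key. If $\mu$ is the label of a core key, computing on one of the chosen tracks gives $\Phi(\mu)=\emptyset$.

*No fresh key occurs twice on a track.* Write $c_i$ and $\mu_i$ for the key and label at step $i$. Suppose $c_i=c_j$ is fresh, of type $s$, with $i<j$ and $j$ minimal. Some step $h$ between them has type outside $\operatorname{st}(s)$. Then $c_i\in\Phi(\mu_h)$, so $c_h$ is fresh. Hence $c_h\in\Phi(\mu_j)\setminus\Phi(\mu_i)$, contradicting $\mu_i=\mu_j$.

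So $\Phi(\mu)$ is the set of all earlier fresh keys of type outside $\operatorname{st}(s)$.

*Rearranging.* Let $\prec$ be the partial order on steps generated by the pairs $i<j$ whose types are distinct and do not commute. Steps of equal type are comparable, and any reordering that respects $\prec$ is obtained by swaps. If $i$ is fresh and $i\prec j$, then $j$ is fresh, since $\Phi(\mu_j)\ne\emptyset$ by induction along a chain.

Consequently, the keys of the fresh $\prec$-predecessors of a step labelled $\mu$ are obtained by starting with $\Phi(\mu)$ and repeatedly applying $\Phi$ to the labels of the keys found. Their partial order is generated by the same relations. This ordered set of keys depends only on $\mu$. Let $\kappa_\mu$ be a linear extension of it.

Reorder the earlier steps as follows: first the core predecessors, then the fresh predecessors in the order $\kappa_\mu$, then the rest. The last group has types in $\operatorname{st}(s)$. This proves (1), with $\mathcal A$ the set of final vertices of short tracks using only core keys.

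For (2), suppose $\mu_i=\mu_j=\mu$ with $i<j$ and $\kappa_\mu$ nonempty. Then step $i$ is fresh, and the step $h$ gives the same contradiction as above.

*The size of $\mathcal A$.* Consider a track of length at most $n$ from a given vertex $v$ that uses only core keys. By Lemma 6(3), the hyperplanes it can cross belong to a list of size $O(L)$ depending only on $v$. Hyperplanes of one type are disjoint, so those of type $s$ that it crosses are the last such hyperplane and those separating that one from $v$. Its endpoint is therefore determined by the last hyperplane of each type, leaving $O(L)^{|S|}$ possibilities. Hence
$$|\mathcal A|\le2\cdot O(L)^{|S|\lceil L/n\rceil}=e^{O(n^2\log n)}.\qquad∎$$

The next lemma says that a repeated label nearly determines the path leading to it, apart from quiet portions.

**Lemma 10.** *Fix a vertex $v$, elements $h_1=1$ and $h_2,\dots,h_k\in\Gamma\setminus\Gamma_n$, states $z_j$ over $h_jv$, and a set $\Lambda$ of $e^{O(n^2)}$ labels. There is a set $\mathcal Q$ of $e^{O(n^2\log n)}$ vertices with the following property.*

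*Let $\sigma$ be a geodesic from $v$ of length at most $L$, and let $\tau_j$ be a track from $z_j$ over $h_j\sigma$. Suppose a step of $\tau_1$, starting at the vertex $x$, has a label that lies in $\Lambda$ or occurs at another step of some $\tau_j$. Then some geodesic from $v$ to $x$ consists of a geodesic ending in $\mathcal Q$ followed by two quiet geodesics.*

*Proof.* Let $\mu$ be the label. First apply Lemma 9 with $z=z'=z_1$. Put $\mathcal A$ into $\mathcal Q$, together with every vertex reached from $\mathcal A$ by spelling the types of $\kappa_\nu$ for some $\nu\in\Lambda$. This handles $\mu\in\Lambda$ and repetitions within $\tau_1$.

Suppose $\mu$ occurs on $\tau_j$ with $j\ge2$. Apply Lemma 9 to $z_1,z_j$, and add its set $\mathcal A$ to $\mathcal Q$. After swaps, $\tau_1$ reads $\kappa_\mu$ from a vertex $a\in\mathcal A$ to a vertex $b$, and $\tau_j$ reads it from $a'\in\mathcal A$ to $b'$. If the types of $\kappa_\mu$ lie in a star, this portion is quiet and we are done.

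Otherwise put $g=\theta(a)^{-1}\theta(a')$. Equality of the first labels gives $g\in G_s$, where $s$ is the first type. Since $s$ is central in $G_s$, the difference $g$ is unchanged after this step. Continuing, $g\in G_s$ for every type $s$ in $\kappa_\mu$. By Lemma 6, $g=1$, so $a'=\gamma a$ and $b'=\gamma b$ for some $\gamma\in\Gamma_n$.

The element $\zeta=h_j^{-1}\gamma$ is nontrivial and is determined by $j,a,a'$. Both $b$ and $\zeta b=h_j^{-1}b'$ lie on geodesics with the same endpoints as $\sigma$. So in $\mathbb H^3$ they lie near a common ray from $v$.

Translation lengths in $\Gamma$ are bounded below, so $[b,\zeta b]$ passes near a point $p$ of the axis of $\zeta$. Hence one of $b,\zeta b$ lies near $[v,p]$. Let $I$ be the perpendicular from $v$ to the axis. Then $b$ lies near the union of $I$, $\zeta^{-1}I$ and the axis. Since $d(v,b)=O(L)$, there are only $O(L)$ possibilities for $b$. Add these to $\mathcal Q$ for all $j,a,a'$. ∎

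## 5. The trace estimate

Expectations are over $\iota$.

**Proposition 11.** *For $1\le r\le e^{n^2}$,*
$$\sum_{\substack{w\in\Gamma_n'\\ d(o,wo)\le r}}|\mathbb E\chi(w)|\le k|X|\exp\Big(\big(\delta+O(\tfrac{\log n}{n})\big)(r+n^3)\Big).$$

*Proof.* **Step 1: blocks.** Put $N=\lceil r/n^3\rceil$. Choose, $\Gamma$-equivariantly, a standard geodesic for each ordered pair of vertices.

For each $w$, the Morse lemma gives *division vertices* $o=v_0,\dots,v_{Nn}=wo$, in order on a geodesic and possibly repeated, with $d(v_{j-1},v_j)\le n^2+O(1)$. Join consecutive ones by standard geodesics, called *blocks*. Their concatenation $\sigma$ is a geodesic. Group the blocks into $N$ *stages* of $n$ blocks each. The constant $C_1$ is chosen so that every stage has length at most $L$.

By (1),
$$\chi(w)=\sum_{i=1}^k\big(\operatorname{tr}A(g_i\sigma)-1\big)\prod_{j<i}\operatorname{tr}A(g_j\sigma).$$
Fix $i$. Think of $k$ particles, with particle $j$ moving along $g_j\sigma$, and call particle $i$ *marked*. Blocks and stages now refer to the marked path $g_i\sigma$. It suffices to bound the contribution of the $i$-th summand by
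$$|X|\exp\big(\delta Nn^3+O(Nn^2\log n)\big).\tag{2}$$

A *window* is a block that is not quiet. By Lemma 5, at most $O(e^{\delta n^2})^{Nn}$ elements $w$ have no window. Each contributes at most $|X|$, so we may assume that there is a window.

**Step 2: centring.** Let $J$ be the projection of $\ell^2(Y)$ onto the constants. The matrix $A(g_i\sigma)-J$ is the product of the block matrices, with $A(\omega)$ replaced by $A(\omega)-J$ for each window $\omega$.

Let $\bar A(\omega)$ be the product of the matrices $\mathbb EA(e)$ over the edges $e$ of $\omega$. For an $s$-edge, $\mathbb EA(e)$ acts by convolution on each coset of $U_s$. By Lemma 8(1), it is within $D^{-1/3}$ in norm of the projection onto $U_s$-invariant functions. Since $\omega$ is not quiet, the subspaces $U_s$ for its types span $Y$, and the product of these projections is $J$. Thus
$$\|\bar A(\omega)-J\|\le O(n^2)D^{-1/3}\le e^{-n^5/5}.$$

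In every window write
$$A(\omega)-J=\big(A(\omega)-\bar A(\omega)\big)+\big(\bar A(\omega)-J\big)$$
and expand. In a given term, call a window *centred* or an *error window* according as the first or second summand is chosen.

A term with more than $N/n$ error windows has size at most $|X|2^{Nn}e^{-Nn^4/5}$. There are $e^{O(Nn^3)}$ pairs consisting of $w$ and a term. So these terms contribute at most $|X|$, and we discard them.

**Step 3: cancellation.** Expand each remaining term as a sum over sequences of states and indices for the particles. A step with key $(\mu,u)$ has weight $1_{\iota(\mu)=u}$ in $A$, and weight $1/D$ in $\bar A$. The matrix $J$ is a uniform jump, with no labels. A centred window of length $p$ therefore has weight
$$\prod_{h=1}^p1_{\iota(\mu_h)=u_h}-D^{-p}.$$
If none of its labels occurs at any other step of any particle, this weight has mean zero and is independent of all other weights. So only *saturated* sequences contribute, meaning those in which every centred window has a marked step whose label occurs at another step.

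For saturated sequences, replace differences of weights by sums. Drop the requirement that the particles return to their initial values, and include the particles $j>i$. These changes only increase the bound.

Each block now has one of five descriptions: quiet, centred using $A$, centred using $\bar A$, error using $\bar A$, or error using $J$. Fix one of the $5^{Nn}$ patterns of descriptions. Realize $\bar A$ by an independent uniform index for each block number and position within the block. Realize $J$ by adding an independent uniform element of $Y$ for each block number.

Fix these auxiliary variables and $\iota$. An element $w$ compatible with the pattern, together with an initial vector $\mathbf y\in Y^k$, now determines a unique *run* of the particles. It suffices to show that the number of pairs $(w,\mathbf y)$ with saturated run is at most (2).

The run up to a given stage is determined by $\mathbf y$ and the division vertices up to that stage. Every step is invertible, so the same holds backwards from the final vector. For the backward description we replace $\sigma$ by $w^{-1}\sigma$, which ends at $o$. This changes no label, because $\Gamma_n'$ is normal in $\Gamma$ and contained in $\Gamma_n$.

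**Step 4: the shape of a stage.** Let $C_0$ be a fellow-travelling constant for geodesics in $\mathcal X$ with the same endpoints. Call a block *flat* if both its endpoints lie within $C_0$ of one quiet geodesic. Given one endpoint of a block, there are $O(e^{2n^2})$ choices for the other. By Lemma 5 there are only $O(e^{\delta n^2})$ choices if the block is flat.

Consider a stage with no error window in a saturated run. Apply Lemma 10 to the states at its start, with $\Lambda$ the set of all labels from earlier stages. This is allowed because there are at most $kNL=e^{O(n^2)}$ such labels, and $g_jg_i^{-1}\notin\Gamma_n$ for $j\ne i$. We obtain a set $\mathcal Q^+$ determined by the past. Reversing time gives a set $\mathcal Q^-$ determined by the future.

We claim that there are $\alpha,\beta\ge0$ with $\alpha+\beta\le n$ such that:

- the endpoints of the first $\alpha$ blocks lie within $C_0$ of a geodesic from the start of the stage to a vertex of $\mathcal Q^+$;
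- the endpoints of the last $\beta$ blocks lie within $C_0$ of a geodesic from the end of the stage to a vertex of $\mathcal Q^-$;
- all but at most six of the other blocks are flat.

Take the last window $\omega$ in the stage containing a marked step whose label is repeated in the same stage or an earlier one. By Lemma 10, the stage up to that step fellow-travels a geodesic to $\mathcal Q^+$ followed by two quiet geodesics. Let $\alpha$ count the blocks before $\omega$ that lie alongside the first portion. At most two blocks straddle the breakpoints, and the other blocks before $\omega$ are flat.

By saturation, the next window $\omega'$ has a label repeated in a later stage. The reversed argument applies to it and defines $\beta$. The blocks between $\omega$ and $\omega'$ are quiet, hence flat. If $\omega$ does not exist, put $\alpha=0$ and let $\omega'$ be the first window. If $\omega'$ does not exist, put $\beta=0$. This proves the claim.

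**Step 5: counting in both directions.** Fix $(\alpha,\beta)$ for each stage with no error window. There are at most $(n+1)^{2N}$ ways to do so.

Count forwards. There are $|X|$ initial vectors. Given the past, the first $\alpha$ blocks of a stage have at most $|\mathcal Q^+|\,O(L)^n$ possibilities. The exceptional blocks and their positions cost $e^{O(n^2)}$. So the number of possibilities for the stage is at most
$$\exp\Big(n^2\big(2\beta+\delta(n-\alpha-\beta)\big)+O(n^2\log n)\Big).$$
At most $N/n$ stages contain an error window. Together they cost $e^{O(Nn^2)}$.

Counting backwards gives the same bound with $2\alpha$ in place of $2\beta$ at every stage. The number of pairs is at most the geometric mean of the two totals. Since $\delta\ge1$,
$$\alpha+\beta+\delta(n-\alpha-\beta)\le\delta n.$$
This gives (2). ∎

## 6. Proof of Theorem 1

Put $t=e^{n^2}/10$. The heat kernel of $\mathbb H^3$ is
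$$p_t(r)=(4\pi t)^{-3/2}\frac r{\sinh r}\,e^{-t-r^2/4t}.$$
Lift the flat bundle associated with $\ell^2_0(X)$ to $\Gamma_n'\backslash\mathbb H^3$. Its spectrum contains the new spectrum of $M_X$. Let $\mathcal F$ be a compact fundamental domain for $\Gamma$. Since $\Gamma_n'$ is normal and $\chi$ is a class function on $\Gamma$, the heat trace gives
$$e^{-t\lambda_{\rm new}(M_X)}\le[\Gamma:\Gamma_n']\int_{\mathcal F}\sum_{w\in\Gamma_n'}\chi(w)\,p_t(d(x,wx))\,dx.$$

Take expectations, use $d(x,wx)=d(o,wo)+O(1)$, and sum over shells of width one.

For radii $r>10t$, use $|\chi|\le|X|$ and the bound $O(e^{2r})$ on the size of a shell. These shells contribute $O(|X|e^{-t})$ to the integral.

For $r\le10t$, use Proposition 11 and the inequality
$$(\delta'-1)r-\frac{r^2}{4t}\le(\delta'-1)^2t,\qquad\delta'=\delta+O\Big(\frac{\log n}n\Big).$$
All remaining factors are $e^{o(t)}$, because $\log|X|=e^{O(n)}=o(t)$. Therefore
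$$\mathbb E\,e^{-t\lambda_{\rm new}(M_X)}\le\exp\big(-t\,(\delta(2-\delta)-o(1))\big).$$

So some choice of $\iota$ gives $\lambda_{\rm new}(M_X)\ge\delta(2-\delta)-o(1)$. For large $n$ this is positive, and $M_X$ is connected. Together with Lemma 7,
$$\delta(2-\delta)-o(1)\le\lambda_{\rm new}(M_X)\le\delta_0(2-\delta_0)+o(1).$$
The degree $|X|$ tends to infinity. Letting $\varepsilon\to0$ and taking a diagonal sequence proves the theorem. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* For $\lambda=1$, take $B$ trivial. In general, Bowen [Bow, Theorem 1.4 and Remark 1] shows that the critical exponents of free convex cocompact subgroups of $\Gamma$ are dense in $[0,2]$. So the numbers $\lambda_0(B\backslash\mathbb H^3)$ are dense in $[0,1]$. Apply Theorem 1 and diagonalize. ∎

A connected cover $M'\to M$ satisfies $\lambda_1(M')=\min(\lambda_1(M),\lambda_{\rm new}(M'))$. So Corollary 3 follows from Corollary 2 and the next lemma.

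**Lemma 12.** *There is a closed orientable arithmetic hyperbolic 3-manifold $M_0$ with $\lambda_1(M_0)\ge1$.*

*Proof.* Let $P$ be the regular right-angled dodecahedron. Its reflection group has finite index in the arithmetic Coxeter group $[4,3,5]$ (see [MR]). Properly colour the faces by $e_1,e_2,e_3,e_1+e_2+e_3\in\mathbb F_2^3$. Any three colours are independent and all have odd weight. So the kernel of the resulting homomorphism to $\mathbb F_2^3$ is torsion-free and orientation-preserving. Let $M_0$ be its quotient.

The inradius of $P$ is less than $0.81$, and its circumradius $\varrho$ is less than $1.227$. The faces have inradius less than $0.63$, and the half-edges have length less than $0.54$.

First suppose an eigenfunction $u$ on $M_0$ vanishes on an invariant locally finite family of planes that comes within $1.18$ of every point. Integrate along the normal geodesics from the nearest plane, where the volume density is $\cosh^2x$. With $v=u\cosh x$ and $\tau\le1.18$,
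$$\int_0^\tau(u'^2-u^2)\cosh^2x\,dx=\int_0^\tau v'^2dx-v(\tau)^2\tanh\tau\ge v(\tau)^2\Big(\frac1\tau-\tanh\tau\Big)\ge0.$$
So the eigenvalue is at least $1$.

Now let $u$ be any nonconstant eigenfunction. We may assume that it transforms by a character of $\mathbb F_2^3$. There are three cases.

*The character is nontrivial.* It equals $-1$ on at least two colours, and $u$ vanishes on all translates of the planes of those faces. Every vertex of $P$ lies on such a face. By convexity of the distance to a plane, each barycentric tetrahedron of $P$ lies within $0.81$ of one of these planes. The estimate above applies.

*The character is trivial, but some reflection symmetry of $P$ does not fix $u$.* The odd part of $u$ vanishes on all translates of the mirror. Every point of $P$ lies within
$$\operatorname{arsinh}\Big(\frac{1+\sqrt5}{2\sqrt3}\sinh\varrho\Big)<1.18$$
of the mirror, so the estimate applies again.

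*The function $u$ is invariant under $[4,3,5]$.* It is then a nonconstant Neumann eigenfunction on a barycentric tetrahedron. This tetrahedron has an edge of length $\varrho$ that subtends right angles at the other two vertices, so it lies in a ball of radius $\varrho/2$. In the Klein model centred on this ball, it is convex with Euclidean diameter at most $2\tanh(\varrho/2)$. The hyperbolic Dirichlet energy is at least the Euclidean one, and the volume density is at most $\cosh^4(\varrho/2)$. The Payne–Weinberger bound $\pi^2/\operatorname{diam}^2$ for convex domains [PW] shows that the eigenvalue is at least $\pi^2/\sinh^2\varrho>1$. ∎
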